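\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cp}{\operatorname{cap}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
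\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tL}{\mathsf{L}}
\newcommand{\tS}{\mathsf{S}}
\newcommand{\tX}{\mathsf{X}}
\newcommand{\tZ}{\mathsf{Z}}

\title{Compact Hyperbolic Coxeter \(4\)-Polytopes with Small Systole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct cocompact reflection groups in hyperbolic \(4\)-space with
arbitrarily small systole.  Their systoles are dense in an interval
\((0,c)\).  More generally, any finite family of pairwise ultraparallel
facets can be perturbed and then completed to a compact Coxeter polytope.
All dihedral angles are \(\pi/2\), \(\pi/4\), or \(\pi/8\), and all the groups
are quasi-arithmetic, with quadratic form
\[
 -\sqrt2\,t^2+u_1^2+u_2^2+u_3^2+u_4^2.
\]

The proof has two ingredients.  The first is a substitute for Scott's convex
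hull construction in certain mirror arrangements that are not right-angled.
The second is a pair of compact Coxeter polytopes, with \(48\) and \(16\)
facets, which have a common tile but whose symmetries generate a nondiscrete
group.  Every calculation is done by hand.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:introduction}

\subsection{The question and the result}

The \emph{systole} of a cocompact lattice in \(\Isom(\HH^n)\) is the least
translation length of a loxodromic element.  For a compact Coxeter polytope
\(P\), let \(\Gamma(P)\) be its reflection group and let \(\sys(P)\) be the
systole of that group.  Coxeter polygons can be deformed to make the systole
small.  In dimension three, Bogachev and Douba observed that the systoles of
the L\"obell polyhedra tend to zero, and explained this by Dehn filling
\cite{BD}.  Neither mechanism is available for \(n\ge4\).  Is the systole of
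a compact Coxeter polytope bounded away from zero in these dimensions?

In dimension four it is not.

\begin{theorem}[Main theorem]
\label{thm:main}
There is a constant \(c>0\) such that every subinterval of \((0,c)\) of
positive length contains the systole of a compact Coxeter polytope in
\(\HH^4\).  In particular, such polytopes can have arbitrarily small systole.
They can be chosen quasi-arithmetic over \(\Q(\sqrt2)\).
\end{theorem}

This follows by prescribing two facets in the next theorem.  Throughout the
paper,
\[
 f(t;u)=-\sqrt2\,t^2+u_1^2+u_2^2+u_3^2+u_4^2,
 \qquad \cO=\Z[\sqrt2,\tfrac12],
\]
and \(\HH^4\) is the hyperbolic space of \(f\).

\begin{theorem}[Prescribed facets]
\label{thm:facets}
There are a constant \(c>0\) and a dense set \(\cH\) of hyperplanes of
\(\HH^4\) with the following property.  Let \(Q\) be a convex polyhedron
bounded by finitely many pairwise ultraparallel members of \(\cH\), and let
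\(K\subset\HH^4\) be compact.  Then there is a compact Coxeter polytope
\(P\subset Q\) such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item every facet of \(Q\) contains a facet of \(P\), and \(P\cap K=Q\cap K\);
\item the dihedral angles of \(P\) lie in \(\{\pi/2,\pi/4,\pi/8\}\), and
  \(\Gamma(P)<\mathrm O(f,\cO)\);
\item every loxodromic element of \(\Gamma(P)\) of translation length less
  than \(c\) is conjugate into \(\Gamma(Q)\).
\end{enumerate}
\end{theorem}

\begin{corollary}[No finite set of pieces]
\label{cor:pieces}
Given finitely many compact convex polytopes in \(\HH^4\), there is a compact
Coxeter \(4\)-polytope that has no face-to-face tiling by isometric copies of
them.
\end{corollary}

\begin{corollary}[Manifolds]
\label{cor:manifolds}
There is an integer \(N\) such that, for every \(\varepsilon>0\), some closed
orientable hyperbolic \(4\)-manifold of systole less than \(\varepsilon\)
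covers a reflection orbifold with degree at most \(N\).
\end{corollary}

Closed hyperbolic \(4\)-manifolds with short geodesics were found by Agol
\cite{Agol}.  His construction works in all dimensions by
Belolipetsky--Thomson \cite{BT} and Bergeron--Haglund--Wise \cite{BHW}.
Douba--Huang proved that systoles of closed hyperbolic \(n\)-manifolds are
dense \cite{DH}, and Huang--Zevenbergen studied extensions of Schottky groups
to lattices \cite{HZ}.  We share Agol's starting point, which is to bring two
hyperplanes close together by a dense group of commensurations.  His next
step is to pass to finite-index subgroups, and these need not be generated by
reflections.  Theorem~\ref{thm:facets} may also be compared with Brooks's
use of circle packings to extend perturbed Kleinian groups to cocompact ones
\cite{Brooks}.

Infinite families of compact Coxeter polytopes above dimension three were
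given by Makarov and by Allcock \cite{Allcock}.  Bogachev--Douba--Raimbault
showed that Makarov's polytopes fall into infinitely many commensurability
classes \cite{BDR}.  Each of these families is glued from finitely many
pieces, so its disjoint facets stay uniformly apart.  To our knowledge,
Theorem~\ref{thm:main} gives the first compact Coxeter polytopes of dimension
at least four with systole tending to zero.  We do not treat dimensions
\(n\ge5\).

\subsection{Definitions and notation}
\label{subsec:definitions}

\paragraph{Hyperbolic space.}
Write \(\langle\ ,\ \rangle\) for the bilinear form with
\(\langle x,x\rangle=f(x)\).  Then \(\HH^4\) is the sheet \(f=-1\), \(t>0\).
Projection to \(t=1\) identifies it with the Klein ball \(|u|^2<\sqrt2\).  The
reflection in a hyperplane \(H\) with unit normal \(e\) is denoted by \(r_H\)
or \(r_e\).  Two distinct hyperplanes \emph{cross} if they meet in \(\HH^4\).
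They are \emph{ultraparallel} if their closures in
\(\overline{\HH}{}^4\) are disjoint.  A \emph{ridge} of a polyhedron is a face
of codimension two.

\paragraph{Caps.}
Fix a base point \(o\), and give \(\partial\HH^4\) the round metric seen from
\(o\).  For a hyperplane \(H\) missing \(o\), let \(H^+\) be the open
half-space that does not contain \(o\), and let \(H^-\) be its complement.
Radial projection from \(o\) maps \(H\) onto an open round ball
\(\Cp(H)\subset\partial\HH^4\).  The diameter of this cap tends to zero as
\(\dist(o,H)\to\infty\).

\paragraph{Coxeter families.}
Let \(Y\) be a finite set of hyperplanes missing \(o\), with unit normals
pointing away from \(o\).  We call \(Y\) a \emph{Coxeter family} if the product
of any two distinct normals belongs to
\begin{equation}
 \{0,\ -\cos(\pi/4),\ -\cos(\pi/8)\}\cup(-\infty,-1].
\label{eq:allowed}
\end{equation}
This holds automatically for a pair whose closed caps are disjoint.  The set
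\(Q(Y)=\bigcap_{H\in Y}H^-\) is then a Coxeter polyhedron.  It is compact
exactly when the caps of \(Y\) cover \(\partial\HH^4\).  Because the products
in \eqref{eq:allowed} are nonpositive, the foot of the perpendicular from
\(o\) to any \(H\in Y\) lies in the interior of all the other half-spaces.
Thus every member of \(Y\) carries a facet.

\paragraph{Nets and layerings.}
The \emph{walls} of a discrete reflection group are the mirrors of all its
reflections.  A \emph{net} is the set of walls of a cocompact reflection group
in which all angles between crossing walls are multiples of \(\pi/4\).  A set
of walls is \emph{right-angled} if any two of its members that cross are
orthogonal.  A \emph{layering} of a net \(\cB\) is an ordered partition
\[
 \cB=\cB_1\sqcup\dots\sqcup\cB_k
\]
in which \(\cB_1,\dots,\cB_{k-1}\) are right-angled and \(\cB_k\) is a union
of two right-angled sets.  A group \emph{preserves} the layering if it
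preserves each \(\cB_i\).  It need not preserve the two halves of \(\cB_k\).

\subsection{The construction in one paragraph}

A compact Coxeter polytope amounts to a finite cover of \(\partial\HH^4\) by
caps that overlap at permitted angles.  Suppose that a partial cover is given,
and that the reflections along its frontier lie, together with those of a net,
in a discrete group preserving a layering of that net.  We show that the cover
can be continued by very small caps from the net.  We then exhibit a net
\(\cN\), an isometry \(\tau\), and a chain of such continuations
\[
 \cN\longrightarrow\cN'\longrightarrow\cM\longrightarrow\tau\cN.
\]
Together with the symmetries of \(\cN\), the isometry \(\tau\) generates a
dense subgroup of \(\Isom(\HH^4)\).  So each prescribed facet can be taken
from its own translate of \(\cN\).  We surround its cap by thin concentric
shells, change the net once in each shell until we reach \(\cN\), and cover
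the rest of the sphere from \(\cN\).

\subsection{Status of the ingredients}

The argument has three parts.
\begin{enumerate}[label=\textbf{P\arabic*.},leftmargin=3em]
\item \emph{Completion.}  Section~\ref{sec:completion} proves the continuation
  statement.  For a right-angled net this is the convex hull argument of Scott
  \cite{Scott}, used in higher dimensions by Agol--Long--Reid \cite{ALR}.  In
  other nets a convex hull can have obtuse angles, and the work consists in
  excluding them.  One step uses separation of walls by other walls, which is
  the dominance relation of Brink--Howlett \cite{BH}.
\item \emph{Explicit data.}  Sections~\ref{sec:data} and \ref{sec:symmetry}
  produce the chain of nets.  The \(48\)-facet polytope that we start from is
  an unfolding of one of Esselmann's polytopes \cite{Esselmann}.  We verify
  directly everything that we use about it.
\item \emph{Standard results.}  The facts quoted without proof are stated as
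  E1--E4 in Section~\ref{sec:external}.
\end{enumerate}

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Walls near infinity}

\begin{lemma}[Mirrors through an ideal point]
\label{lem:ideal}
In a cocompact discrete subgroup of \(\Isom(\HH^4)\), finitely many
reflections whose mirrors share an ideal point generate a finite group.
\end{lemma}

\begin{proof}
The group they generate preserves each horosphere centered at that point, so
it has no loxodromic element.  By E3 it has no parabolic element either.  Its
elements are therefore elliptic, hence of finite order by discreteness, and E3
shows that the group is finite.
\end{proof}

\begin{lemma}[Finite saturation]
\label{lem:saturation}
Let \(\Gamma\) be a cocompact discrete group, \(\cB\) a locally finite
\(\Gamma\)-invariant set of hyperplanes, and \(Y\) a finite set of hyperplanes
whose reflections lie in \(\Gamma\).  Every finite subset of \(\cB\) is
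contained in a finite set \(X\subset\cB\) such that
\begin{equation}
 x\in X\iff r_Fx\in X
 \qquad\text{whenever }F\in Y\text{ crosses }x\in\cB.
\label{eq:saturated}
\end{equation}
\end{lemma}

We call a set satisfying \eqref{eq:saturated} \emph{\(Y\)-saturated}.

\begin{proof}
Join \(x\) to \(r_Fx\) whenever \(F\in Y\) crosses \(x\).  This is a symmetric
relation, so it defines a graph on \(\cB\).  It suffices to show that all
components of the graph are finite.

For \(\xi\in\partial\HH^4\), let \(Y_\xi\) consist of the members of \(Y\)
having \(\xi\) as an ideal point.  Their reflections generate a group
\(\Gamma_\xi\), finite by Lemma~\ref{lem:ideal}.  Choose a
\(\Gamma_\xi\)-invariant open neighborhood \(U_\xi\) of \(\xi\) in
\(\overline{\HH}{}^4\) that misses the other members of \(Y\).  If
\(x\subset U_\xi\), then the component of \(x\) is contained in the finite
orbit \(\Gamma_\xi x\).

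By local finiteness, the Euclidean diameters of the members of \(\cB\) in the
ball model tend to zero.  Since \(\partial\HH^4\) is compact, all but finitely
many of them lie in some \(U_\xi\).  An infinite component would contain such
a member, which is impossible.
\end{proof}

\begin{lemma}[No right triangles]
\label{lem:triangle}
If three walls of a net cross pairwise and two of them are orthogonal, then
all three have a common point.
\end{lemma}

\begin{proof}
The Gram determinant of the unit normals is \(1-\alpha^2-\beta^2\), where
\(\alpha^2,\beta^2\in\{0,\frac12\}\).  If it is positive, the normals span a
positive definite subspace and the walls meet.  Suppose that it is zero.  If
the normals are dependent, the third wall contains the intersection of the
first two.  Otherwise their span contains a nonzero null vector orthogonal to
all three.  By Lemma~\ref{lem:ideal} the three reflections then generate a
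finite group, and a fixed point of that group lies on all three walls.
\end{proof}

\subsection{Short elements of a reflection group}

\begin{lemma}
\label{lem:short}
Let \(P\) be a Coxeter polytope, \(p\in P\), and \(c>0\).  Every
\(\gamma\in\Gamma(P)\) with \(\dist(p,\gamma p)<c\) is a product of
reflections in facets of \(P\) that meet the open ball of radius \(c\) about
\(p\).
\end{lemma}

\begin{proof}
The ball meets the interiors of \(P\) and \(\gamma P\).  Join them inside the
ball by a generic path.  The chambers along the path give an expression
\(\gamma=r_1\cdots r_m\) in the facet reflections.  The folding map
\(\HH^4\to P\) sends the \(i\)th crossing point to the facet belonging to
\(r_i\).  This map fixes \(p\) and is \(1\)-Lipschitz, so that facet meets the
ball.
\end{proof}

\section{Completing a Coxeter family}
\label{sec:completion}

In this section \(\cB\) is a net with a layering \(\cB_1,\dots,\cB_k\), and
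\(\Gamma\) is a discrete group that preserves the layering and contains the
reflections in \(\cB\).  In particular, \(\Gamma\) is cocompact.  The base
point \(o\) lies on no wall of \(\cB\).

\subsection{Global completion}

\begin{proposition}
\label{prop:completion}
Let \(Y\) be a Coxeter family whose reflections lie in \(\Gamma\), and let
\(R>0\).  There is a finite set \(Y'\subset\cB\) of walls at distance greater
than \(R\) from \(o\) such that \(Y\cup Y'\) is a Coxeter family and
\(Q(Y\cup Y')\) is compact.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of walls.}
Increase \(R\) so that it exceeds \(\dist(o,F)\) for all \(F\in Y\).  Put
\(Y_0=Y\).  For \(i=1,\dots,k\) in turn, make the following choices.
\begin{itemize}
\item Choose a closed ball \(\Omega_i\) about \(o\), of radius at least
  \(R\), that contains \(r_Fo\) for every \(F\in Y_{i-1}\).
\item By Lemma~\ref{lem:saturation}, choose a finite \(Y_{i-1}\)-saturated set
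  \(X_i\subset\cB_i\) containing every wall of \(\cB_i\) that meets
  \(\Omega_i\).
\item Put \(Y_i=Y_{i-1}\cup X_i\).
\end{itemize}
Define
\[
 \cK_i=\cB_i\setminus X_i\quad(i<k),\qquad
 \cK_k=\{x\in\cB_k:\ x\subset z^+\text{ for some }z\in\cB_k\setminus X_k\}.
\]
Call the members of \(\cK=\bigcup_i\cK_i\) \emph{kept}.  All of them are at
distance greater than \(R\) from \(o\).  We will show that
\[
 P=Q(Y)\cap\bigcap_{x\in\cK}x^-
\]
is the required polytope.

\smallskip
\emph{Step 2: reflection property.}  We claim that
\begin{equation}
 x\in\cK_i,\quad F\in Y_{i-1},\quad F\text{ crosses }x
 \qquad\Longrightarrow\qquad r_Fx\in\cK_i.
\label{eq:reflect}
\end{equation}
For \(i<k\) this is saturation.  For \(i=k\), take
\(z\in\cB_k\setminus X_k\) with \(x\subset z^+\).  The hyperplane \(F\) meets
\(z^+\).  It also meets \(\Omega_k\), at the midpoint of \(o\) and \(r_Fo\),
and \(\Omega_k\) lies in the interior of \(z^-\).  Hence \(F\) crosses \(z\),
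and saturation gives \(r_Fz\in\cB_k\setminus X_k\).  Since \(r_Fo\notin z^+\),
we have \(r_F(z^+)=(r_Fz)^+\).  This half-space contains \(r_Fx\), which
proves \eqref{eq:reflect}.

\smallskip
\emph{Step 3: a third wall.}  We claim that
\begin{equation}
 \text{if kept walls }x,y\text{ cross at angle }\pi/4,
 \text{ then a third kept wall contains }x\cap y.
\label{eq:third}
\end{equation}
The walls of \(\cB\) containing \(x\cap y\) are the four hyperplanes
\(x,y,r_xy,r_yx\).

Suppose first that \(x\in\cB_i\) and \(y\in\cB_j\) with \(i<j\).  Put
\(F=r_yx\in\cB_i\).  If \(F\) is kept, we are done.  Otherwise
\(F\in X_i\subset Y_{j-1}\), because \(i<k\).  Then \(r_Fy\) is kept by
\eqref{eq:reflect}.  It is orthogonal to \(y\), so it differs from both \(x\)
and \(y\).

Suppose next that \(x\) and \(y\) lie in the same layer.  That layer is not
right-angled, so it is \(\cB_k\), and all four walls belong to it.  Take
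\(z\in\cB_k\setminus X_k\) with \(x\subset z^+\).  Each of the four walls
contains \(x\cap y\subset z^+\).  So it either crosses \(z\), or lies in
\(z^+\) and is kept.  If two of them crossed \(z\), we would have three
pairwise crossing walls of \(\cB_k\) without a common point.  Two of these
three lie in the same right-angled half of \(\cB_k\), contrary to
Lemma~\ref{lem:triangle}.  Hence at least three of the four walls are kept.

\smallskip
\emph{Step 4: compactness.}
If the closed convex set \(P\) is unbounded, it contains a ray from \(o\) to
some \(\xi\in\partial\HH^4\).  The chambers of \(\cB\) are compact and \(o\) is
on no wall, so the ray crosses infinitely many walls transversally.  None of
them is kept.  As the sets \(X_i\) are finite, infinitely many of them belong
to \(\cB_k\setminus X_k\).  Fix one such wall \(z\), so that
\(\xi\in\Cp(z)\).  In the ball model the other walls shrink to \(\xi\), so one
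of them lies in \(z^+\).  That wall is kept, a contradiction.

Thus \(P\) is compact.  It has finitely many facets because \(\cB\) is locally
finite.  It agrees with \(Q(Y)\) within distance \(R\) of \(o\), so every
member of \(Y\) still carries a facet.

\smallskip
\emph{Step 5: dihedral angles.}
Consider a ridge of \(P\) with interior angle \(\theta\in(0,\pi)\).  In the
normal plane, \(P\) is the sector between the directions \(0\) and \(\theta\).
No kept wall through the ridge has direction in \((0,\theta)\) modulo \(\pi\).
There are three cases.

If both facets come from \(Y\), then \(\theta\in\{\pi/2,\pi/4,\pi/8\}\) by
hypothesis.

If both come from kept walls, then \(\theta\) is a multiple of \(\pi/4\).  For
\(\theta=3\pi/4\), statement \eqref{eq:third} would give a kept wall with
direction \(\pi/4\) or \(\pi/2\).  So \(\theta\) is \(\pi/4\) or \(\pi/2\).

Finally, let \(F\in Y\) have direction \(0\) and let a kept wall \(x\) have
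direction \(\theta\).  By \eqref{eq:reflect} the wall \(r_Fx\), of direction
\(\pi-\theta\), is kept.  Therefore \(\theta\le\pi/2\).  Also \(2\theta\) is a
multiple of \(\pi/4\), since \(x\) and \(r_Fx\) belong to a net.  It remains
to exclude \(\theta=3\pi/8\).  In that case \(x\) and \(r_Fx\) cross at angle
\(\pi/4\), and \eqref{eq:third} gives a kept wall of direction \(\pi/8\) or
\(7\pi/8\).  These two walls are exchanged by \(r_F\), so both are kept by
\eqref{eq:reflect}.  The first enters the sector, which is impossible.

All angles of \(P\) are thus \(\pi/2\), \(\pi/4\), or \(\pi/8\).  By E2 its
facet hyperplanes form a Coxeter family.  Let \(Y'\) consist of those not in
\(Y\).
\end{proof}

\subsection{Local completion}

\begin{corollary}
\label{cor:local}
Let \(Y\) be a Coxeter family and let \(\Sigma\subset\partial\HH^4\) be
compact.  Assume that \(r_F\in\Gamma\) for each \(F\in Y\) whose closed cap
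meets \(\Sigma\).  For every \(R>0\) there is a finite set \(Y'\subset\cB\)
such that \(Y\cup Y'\) is a Coxeter family whose caps cover \(\Sigma\).  Each
member of \(Y'\) is at distance greater than \(R\) from \(o\), and its cap
meets \(\Sigma\).
\end{corollary}

\begin{proof}
Let \(Y_\Sigma\) be the set of members of \(Y\) whose closed caps meet
\(\Sigma\).  The other closed caps are at a positive distance from \(\Sigma\).
Increase \(R\) so that hyperplanes farther than \(R\) from \(o\) have caps of
diameter smaller than this distance.  Apply
Proposition~\ref{prop:completion} to \(Y_\Sigma\), and discard the new walls
whose caps miss \(\Sigma\).  The remaining set \(Y'\) forms a Coxeter family
with \(Y_\Sigma\), and their caps together cover \(\Sigma\).  The closed caps
of \(Y'\) are disjoint from those of \(Y\setminus Y_\Sigma\).
\end{proof}

\section{A ten-facet polytope and its three nets}
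\label{sec:data}

\subsection{Normals and the exact Gram matrix}

Put
\[
 h=\frac1{\sqrt2},\qquad \kappa=\cos\frac\pi8,\qquad
 \mu=\sqrt2\,\kappa,\qquad w=1+\sqrt2.
\]
Both \(\mu\) and \(w\) exceed one.  Let \(e_1,\dots,e_4\) be the standard basis
of \(\R^4\), and let \(\Phi\) consist of the \(48\) unit vectors
\[
 \pm e_i,\qquad h(\pm e_i\pm e_j)\quad(i<j),\qquad
 \tfrac12(\pm1,\pm1,\pm1,\pm1).
\]
These are the directions of the roots of \(F_4\), so \(\Phi\) is invariant
under the reflection along any of its members.  For \(\theta\in\Phi\) define
the unit spacelike vector
\[
 n(\theta)=\frac{(1;\sqrt2\,\theta)}{\sqrt{2-\sqrt2}}.
\]
Since \(4\kappa^2=2+\sqrt2\), we have
\begin{equation}
 \langle n(\theta),n(\theta')\rangle
   =\frac{2\,\theta\cdot\theta'-\sqrt2}{2-\sqrt2},
 \qquad
 \langle n(\theta),(0;\alpha)\rangle=2\kappa\,\theta\cdot\alpha.
\label{eq:products}
\end{equation}
The first expression equals \(0,-h,-w\) for
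\(\theta\cdot\theta'=h,\frac12,0\), respectively.  In the Klein model, the
inequalities \(\langle x,n(\theta)\rangle\le0\) define
\[
 D=\{u\in\R^4:\ u\cdot\theta\le1\text{ for all }\theta\in\Phi\}.
\]

\begin{lemma}
\label{lem:compact}
The Euclidean polytope \(D\) lies in the open ball \(|u|^2<\sqrt2\).  It is
therefore a compact subset of \(\HH^4\).
\end{lemma}

\begin{proof}
By symmetry, assume \(u_1\ge u_2\ge u_3\ge u_4\ge0\).  On \(D\) we have
\(u_1\le1\), \(u_1+u_2\le\sqrt2\), and \(\sum u_i\le2\).  Hence
\[
 |u|^2\le u_1^2+u_2(u_2+u_3+u_4)\le u_1^2+u_2(2-u_1).
\]
If \(u_1\le h\), the right side is at most \(2u_1\le\sqrt2\).  If
\(h\le u_1\le1\), it is at most
\[
 u_1^2+(\sqrt2-u_1)(2-u_1)=\sqrt2+2(u_1-1)(u_1-h)\le\sqrt2.
\]
Equality throughout would force \(u_1\in\{h,1\}\), \(u_2=\sqrt2-u_1\),
\(u_3,u_4\in\{0,u_2\}\), and \(\sum u_i=2\).  Then \((2-u_1)/u_2\) would be an
integer.  But it is \(2\sqrt2-1\) or \(1+\sqrt2\).
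\end{proof}

Now define ten unit normals:
\begin{align*}
 l_1&=(0;h(e_2-e_1)), & l_2&=(0;h(e_4-e_3)),\\
 s_1&=(0;-e_2),       & s_2&=(0;-e_4),\\
 a&=n(h(e_1+e_3)),    & b&=n(\tfrac12(1,1,1,1)),\\
 p_1&=n(h(e_1+e_2)),  & p_2&=n(h(e_3+e_4)),\\
 q_1&=n(e_1),         & q_2&=n(e_3).
\end{align*}
Let \(C\) be the polyhedron with these outward normals.  The first four cut
out the cone \(u_1\ge u_2\ge0\), \(u_3\ge u_4\ge0\).  It is a chamber for the
finite reflection group of type \(B_2\times B_2\) acting on the two coordinate
planes.  That group has six orbits on \(\Phi\), and the last six normals come
from their representatives in the cone.  For \(u\) in the cone, these
representatives maximize \(u\cdot\theta\) on their orbits.  So \(C\) is the
intersection of \(D\) with the cone, and it is compact.

By \eqref{eq:products}, the Gram matrix of \(C\) is
\begin{equation}
\begin{array}{c|cccccccccc}
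   &l_1&l_2&s_1&s_2&a&b&p_1&p_2&q_1&q_2\\ \hline
l_1&1&0&-h&0&-\kappa&0&0&0&-\mu&0\\
l_2&0&1&0&-h&-\kappa&0&0&0&0&-\mu\\
s_1&-h&0&1&0&0&-\kappa&-\mu&0&0&0\\
s_2&0&-h&0&1&0&-\kappa&0&-\mu&0&0\\
a  &-\kappa&-\kappa&0&0&1&0&-h&-h&0&0\\
b  &0&0&-\kappa&-\kappa&0&1&0&0&-h&-h\\
p_1&0&0&-\mu&0&-h&0&1&-w&0&-w\\
p_2&0&0&0&-\mu&-h&0&-w&1&-w&0\\
q_1&-\mu&0&0&0&0&-h&0&-w&1&-w\\
q_2&0&-\mu&0&0&0&-h&-w&0&-w&1
\end{array}
\label{eq:gram}
\end{equation}
Thus \(C\) is a compact Coxeter polytope.  Put \(W=\Gamma(C)\).  Since
\(2-\sqrt2\) is a unit of \(\cO\), the reflection formula gives
\(W<\mathrm O(f,\cO)\).

\subsection{Types of walls}

Divide the facets of \(C\) into five types:
\[
 \tL:\ l_1,l_2;\qquad \tS:\ s_1,s_2;\qquad \tA:\ a;\qquad \tB:\ b;\qquad
 \tZ:\ p_1,p_2,q_1,q_2.
\]
All finite Coxeter labels of \(W\) are even.  So for each type \(\tX\) there is
a homomorphism \(\chi_{\tX}:W\to\Z/2\) that is nonzero on precisely the
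generators of that type.  In particular, generators of different types are not
conjugate, and every wall of \(W\) has a well-defined type.  We use the same
five letters for the corresponding \(W\)-invariant sets of walls.

If two walls cross, the set of all walls containing their intersection is
called a \emph{pencil}.  By E1, it is a translate of the pencil of two facets
of \(C\) that meet at some angle \(\pi/m\).  It consists of \(m\) equally
spaced walls, whose types alternate between those of the two facets.  From
\eqref{eq:gram}, the pencils with \(m>2\) have types
\begin{equation}
 (\tL,\tS),\ (\tA,\tZ),\ (\tB,\tZ)\quad(m=4),\qquad
 (\tL,\tA),\ (\tS,\tB)\quad(m=8).
\label{eq:pencils}
\end{equation}
Call \(\tL\) and \(\tA\) \emph{partners}, and likewise \(\tS\) and \(\tB\).
Write \(\tX^*\) for the partner of \(\tX\).

\begin{lemma}[Two colors]
\label{lem:colors}
The set \(\tZ\) is right-angled.  Each \(\tX\in\{\tL,\tS,\tA,\tB\}\) is a
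disjoint union of two right-angled sets \(\tX^0,\tX^1\), both invariant under
\(\ker\chi_{\tX^*}\).
\end{lemma}

\begin{proof}
By \eqref{eq:pencils}, two crossing walls of the same type are orthogonal
unless their pencil has \(m=8\).  This proves the first assertion.

For \(H\in\tX\), choose a chamber \(gC\) having a facet in \(H\), and give
\(H\) the color \(\chi_{\tX^*}(g)\).  We check that the choice does not
matter.  Every pencil has an even number of walls, so every ridge in \(H\)
lies on a wall orthogonal to \(H\).  Consequently any two chambers with a facet
in \(H\) are related by a sequence of reflections in \(H\) and in walls
orthogonal to \(H\).  None of these walls has type \(\tX^*\), since walls of
partner types cross only at odd multiples of \(\pi/8\).  The color is
therefore well defined.

An element \(\gamma\in W\) changes colors by \(\chi_{\tX^*}(\gamma)\).  Two
walls of type \(\tX\) that cross without being orthogonal are at angle
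\(\pi/4\) in a pencil with \(m=8\).  The wall between them has type
\(\tX^*\), and its reflection exchanges them.  So their colors differ.
\end{proof}

\subsection{The three nets}

Select some of the five types, and let \(W'\) be the group generated by the
facet reflections of the other types.  The chambers that can be reached from
\(C\) without crossing a selected wall are the \(gC\) with \(g\in W'\).  The
reflections in the selected walls generate a subgroup of \(W\) with no further
walls, because \(\chi_{\tX}\) vanishes on it for every omitted type \(\tX\).
This subgroup has chamber \(W'C\), so it is cocompact when \(W'\) is finite.
The outward normals of \(W'C\) are the \(W'\)-images of the selected normals
of \(C\).

We make the three selections in Table~\ref{tab:nets}.

\begin{table}[ht]
\centering
\begin{tabular}{@{}llll@{}}
\toprule
walls & omitted normals & layering & preserved by\\
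\midrule
\(\cN=\tZ\cup\tA\cup\tB\) & \(l_1,l_2,s_1,s_2\)
  & \((\tZ,\ \tA\cup\tB)\) & \(W\)\\
\(\cN'=\tZ\cup\tL\cup\tB\) & \(a,s_1,s_2\)
  & \((\tZ,\ \tL\cup\tB)\) & \(W\)\\
\(\cM=\tZ\cup\tL\cup\tS\) & \(a,b\)
  & \((\tZ,\ \tL^0,\ \tL^1,\ \tS)\) & \(\ker\chi_{\tA}\)\\
\bottomrule
\end{tabular}
\caption{Three nets contained in the set of walls of \(W\).}
\label{tab:nets}
\end{table}

\begin{proposition}
\label{prop:nets}
Each row of Table~\ref{tab:nets} gives a net, a layering of it, and a group
preserving that layering.  The polytope \(D\) is a chamber of \(\cN\), and
\[
 M=C\cup r_aC\cup r_bC\cup r_ar_bC
\]
is a chamber of \(\cM\).
\end{proposition}

\begin{proof}
By \eqref{eq:gram}, the omitted reflections generate finite groups of types
\(B_2\times B_2\), \(A_1^3\), and \(A_1^2\).  This gives cocompactness and the
two chambers.  No row contains two partner types, so \eqref{eq:pencils} shows
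that all angles are multiples of \(\pi/4\).

A wall of type \(\tB\) crosses walls of types \(\tA\) and \(\tL\) only at right
angles.  Hence \(\tA^i\cup\tB^i\) and \(\tL^i\cup\tB^i\) are right-angled for
\(i=0,1\).  The remaining assertions are in Lemma~\ref{lem:colors}.
\end{proof}

\section{The extra symmetry and the dense group}
\label{sec:symmetry}

\subsection{Two reflections}

Let \(\rho\) be the reflection with normal
\((0;\frac12,\frac12,\frac12,\frac12)\).  It preserves \(\Phi\), and hence
\(D\).  A net is determined by any one of its chambers, so \(\rho\cN=\cN\).
Define a second reflection by
\[
 \tau(t;u_1,u_2,u_3,u_4)=\bigl(t;\ h(u_1+u_2),\ h(u_1-u_2),\ u_3,\ u_4\bigr).
\]
Its unit normal is \((0;-\sin\frac\pi8,\cos\frac\pi8,0,0)\).  Both \(\rho\) and
\(\tau\) belong to \(\mathrm O(f,\cO)\).

\begin{lemma}[The extra symmetry]
\label{lem:tau}
One has \(\tau M=M\), and therefore \(\tau\cM=\cM\).
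\end{lemma}

\begin{proof}
The reflections \(r_a\) and \(r_b\) commute.  The first fixes \(s_i,q_i\), and
the second fixes \(l_i,p_i\).  So the outward normals of \(M\) are
\(l_i,s_i,p_i,q_i\), together with
\[
 r_al_i=l_i+2\kappa a,\quad r_bs_i=s_i+2\kappa b,\quad
 r_ap_i=p_i+\sqrt2\,a,\quad r_bq_i=q_i+\sqrt2\,b.
\]
Here \(2\kappa a=w(1;1,0,1,0)\) and \(2\kappa b=w(1;h,h,h,h)\).  Put
\(v=1+h\), so that \(v=wh=w-h\).  Up to positive factors, the sixteen normals
are as follows.
\[
\begin{array}{ll@{\qquad\qquad}ll}
 l_1&(0;-h,h,0,0)        & s_1&(0;0,-1,0,0)\\
 p_1&(1;1,1,0,0)         & q_1&(1;\sqrt2,0,0,0)\\
 r_al_2&(w;w,0,v,h)      & r_bs_2&(w;v,v,v,h)\\
 r_ap_2&(w;\sqrt2,0,w,1) & r_bq_2&(w;1,1,w,1)\\[6pt]
 l_2&(0;0,0,-h,h)        & s_2&(0;0,0,0,-1)\\
 p_2&(1;0,0,1,1)         & q_2&(1;0,0,\sqrt2,0)\\
 r_al_1&(w;v,h,w,0)      & r_bs_1&(w;v,h,v,v)\\
 r_ap_1&(w;w,1,\sqrt2,0) & r_bq_1&(w;w,1,1,1)
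\end{array}
\]
The map \(\tau\) exchanges the two vectors in each of the first four rows.  In
the last four rows, \((u_1,u_2)\) is a multiple of \((w,1)\), so \(\tau\) fixes
all eight vectors.
\end{proof}

\subsection{A nonintegral cyclic product}

Put
\[
 \Lambda=\langle W,\rho,\tau\rangle<\mathrm O(f,\cO).
\]

\begin{lemma}[Density]
\label{lem:dense}
The group \(\Lambda\) is dense in \(\Isom(\HH^4)\).
\end{lemma}

\begin{proof}
The mirrors of \(\rho\) and \(\tau\) both pass through the center of the Klein
ball.  If \(\varphi\) is the angle between them, the cyclic product of their
doubled Gram entries is
\[
 4\cos^2\varphi=\Bigl(\cos\frac\pi8-\sin\frac\pi8\Bigr)^2=1-\frac1{\sqrt2}.
\]
Multiplying this number by its Galois conjugate gives \(1/2\), so it is not an
algebraic integer.  Hence \(\varphi\notin\pi\Q\).  The rotation \(\rho\tau\)
has infinite order, and \(\Lambda\) is not discrete.

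The Lie algebra of the closure of \(\Lambda\) is thus nonzero.  It is
invariant under the lattice \(W\), so it is all of \(\mathfrak{so}(4,1)\) by
E4.  Finally, \(\Lambda\) contains reflections, so it meets both components of
\(\Isom(\HH^4)\).
\end{proof}

\subsection{Chains of nets}

\begin{definition}
\label{def:arrow}
For nets \(\cA\) and \(\cB\), write \(\cA\to\cB\) if there are
\(\lambda\in\Lambda\) and a subgroup \(\Gamma\) of \(\lambda W\lambda^{-1}\)
that contains the reflections in \(\cA\cup\cB\) and preserves a layering of
\(\cB\).
\end{definition}

This relation is invariant under translating both nets by an element of
\(\Lambda\).

\begin{proposition}
\label{prop:chain}
For every \(\lambda\in\Lambda\) and every sufficiently large integer \(n\),
there is a chain
\[
 \lambda\cN=\cA_0\to\cA_1\to\dots\to\cA_n=\cN.
\]
\end{proposition}

\begin{proof}
Proposition~\ref{prop:nets}, with \(\Gamma=W\), gives \(\cN\to\cN\),
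\(\cN\to\cN'\), and \(\cM\to\cN\).  Neither \(\cN'\) nor \(\cM\) has a wall of
type \(\tA\), so \(\Gamma=\ker\chi_{\tA}\) gives \(\cN'\to\cM\).  Translating
\(\cM\to\cN\) by \(\tau\) and using Lemma~\ref{lem:tau}, we obtain
\[
 \cN\to\cN'\to\cM\to\tau\cN.
\]

Consider the set of \(g\in\Lambda\) for which some chain leads from \(\cN\) to
\(g\cN\).  It contains \(\tau\).  It also contains \(W\) and \(\rho\), which
preserve \(\cN\).  It is closed under products, since a chain from \(\cN\) to
\(g'\cN\) translates to one from \(g\cN\) to \(gg'\cN\).  The generators of
\(\Lambda\) are involutions, so this set is all of \(\Lambda\).  Take
\(g=\lambda^{-1}\), translate the chain by \(\lambda\), and lengthen it by
steps \(\cN\to\cN\).
\end{proof}

\section{Proofs of the theorems and corollaries}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:facets}]
Put
\[
 c=\sys(C)>0,\qquad \cH=\bigcup_{\lambda\in\Lambda}\lambda\cN.
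\]
By Lemma~\ref{lem:dense}, the set \(\cH\) is dense in the space of
hyperplanes.

Let \(H_1,\dots,H_m\) be the facet hyperplanes of \(Q\).  Choose \(o\) in the
interior of \(Q\), off the countably many walls of the groups
\(\lambda W\lambda^{-1}\) with \(\lambda\in\Lambda\).  The caps
\(\Sigma^j_0=\Cp(H_j)\) have pairwise disjoint closures.  By
Proposition~\ref{prop:chain}, there are chains of a common length \(n\ge1\),
\[
 \cA^j_0\to\cA^j_1\to\dots\to\cA^j_n=\cN,\qquad H_j\in\cA^j_0.
\]

\smallskip
\emph{The shells.}
Choose \(\eta>0\) so that the caps \(\Sigma^j_0\) are more than
\(2(n+2)\eta\) apart.  For \(1\le i\le n\), define compact sets
\begin{align*}
 \Sigma^j_i&=\{\xi\in\partial\HH^4\setminus\Sigma^j_0:\
   (i-1)\eta\le\dist(\xi,\Sigma^j_0)\le i\eta\},\\
 \Sigma_\infty&=\{\xi\in\partial\HH^4:\
   \dist(\xi,\Sigma^j_0)\ge n\eta\text{ for all }j\}.
\end{align*}
Call these sets and the caps \(\Sigma^j_0\) \emph{regions}.  They cover the
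sphere.  Assign the net \(\cA^j_i\) to \(\Sigma^j_i\), and the net \(\cN\) to
\(\Sigma_\infty\).  Call the pairs \((\Sigma^j_{i-1},\Sigma^j_i)\) and
\((\Sigma^j_n,\Sigma_\infty)\) \emph{consecutive}.  By the triangle
inequality,
\begin{equation}
 \text{two distinct regions that are not consecutive are at least }\eta
 \text{ apart.}
\label{eq:apart}
\end{equation}

Choose \(R\) so large that \(K\) lies within distance \(R\) of \(o\), and so
that every hyperplane \(H\) with \(\dist(o,H)>R\) has the following two
properties.
\begin{enumerate}[label=(\alph*)]
\item The cap of \(H\) has diameter less than \(\eta/4\).
\item Every ball of radius \(c\) that meets \(H\) misses \(o\), and its radial
  projection has diameter less than \(\eta/4\).
\end{enumerate}

\smallskip
\emph{The polytope.}
Start with the Coxeter family \(\{H_1,\dots,H_m\}\), and attach \(H_j\) to the
region \(\Sigma^j_0\).  Treat the shells \(\Sigma^j_i\) in order of increasing
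\(i\), and treat \(\Sigma_\infty\) last.  For each of these regions, use
Corollary~\ref{cor:local} to enlarge the family by walls of the assigned net,
farther than \(R\) from \(o\), so that the region is covered.  Attach the new
walls to that region.  Their caps meet it.

We check the hypothesis of the corollary.  Suppose that the closed cap of an
earlier hyperplane meets the current region.  By (a), the region to which it
is attached is within \(\eta/4\) of the current one.  By \eqref{eq:apart}, it
is the first member of a consecutive pair ending in the current region.  For
\(\Sigma^j_i\), all such hyperplanes therefore belong to \(\cA^j_{i-1}\), and
the relation \(\cA^j_{i-1}\to\cA^j_i\) provides the group \(\Gamma\).  For
\(\Sigma_\infty\), they all belong to \(\cN\), and we use \(\cN\to\cN\).

The result is a Coxeter family \(Y\) whose caps cover the sphere.  So
\(P=Q(Y)\) is a compact Coxeter polytope with the stated angles.  Every
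\(H_j\) carries a facet of \(P\), and \(K\subset H^-\) for every new wall
\(H\).  All the reflections used belong to \(\Lambda\).  This proves (i) and
(ii).

\smallskip
\emph{Short elements.}
Let \(\gamma\in\Gamma(P)\) be loxodromic, of translation length less than
\(c\).  After conjugation, its axis passes through a point \(p\in P\).  Let
\(J\subset Y\) be the set of hyperplanes meeting the open ball of radius \(c\)
about \(p\).  By Lemma~\ref{lem:short}, \(\gamma\) is a product of reflections
in members of \(J\).

Suppose that \(J\) contains a new wall.  By (b), the caps of all members of
\(J\) meet a single set of diameter less than \(\eta/4\).  By (a), the regions
to which they are attached are then pairwise less than \(3\eta/4\) apart.  By
\eqref{eq:apart}, they form one region or one consecutive pair, since no three
regions are pairwise consecutive.  Definition~\ref{def:arrow} now places all
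the reflections in \(J\), and hence \(\gamma\), in one conjugate of \(W\).
This contradicts the definition of \(c\).  Therefore
\(J\subset\{H_1,\dots,H_m\}\), which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(I\subset(0,c)\) be a nonempty open interval.  Since \(\cH\) is dense, it
contains ultraparallel hyperplanes \(H_1,H_2\) at a distance \(d\) with
\(2d\in I\).  Apply Theorem~\ref{thm:facets} to the region \(Q\) between them,
with \(K\) their common perpendicular.

The group \(\Gamma(Q)\) is infinite dihedral, and it is contained in
\(\Gamma(P)\) by (i).  The translation lengths of its loxodromic elements are
the positive multiples of \(2d\).  By (iii), it follows that
\[
 \sys(P)=2d\in I.
\]
The Galois conjugate of \(f\) is positive definite.  By (ii), \(\Gamma(P)\) is
a lattice contained in \(\mathrm O(f,\Q(\sqrt2))\), so it is quasi-arithmetic
in the sense of Vinberg \cite{Vinberg67}.
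\end{proof}

\begin{remark}
These groups are nonarithmetic once \(d\) is small.  The cyclic product
\(4\cosh^2d\) lies in \(\Q(\sqrt2)\), and its conjugate lies in \([0,4]\) by
the Cauchy--Schwarz inequality for the conjugate form.  Only finitely many
algebraic integers of this field in \((4,5)\) have that property.  Vinberg's
criterion \cite{Vinberg67} requires all cyclic products of the doubled Gram
matrix of an arithmetic Coxeter polytope to be integral.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:pieces}]
Suppose that a convex polytope is tiled face-to-face by copies of the given
pieces, and let \(F,F'\) be disjoint facets of it.  Subdivide the tiling
barycentrically, using the normalized sum of the vertices of each face as its
barycenter.  Only finitely many isometry types of simplices can occur, and
\(F,F'\) are subcomplexes.

Assign the value \(1\) to the vertices in \(F\) and the value \(0\) to all
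other vertices.  Extend over each simplex linearly in projective barycentric
coordinates.  The resulting function is continuous, equals \(1\) on \(F\), and
vanishes on \(F'\).  It has a Lipschitz constant depending only on the pieces.
So \(\dist(F,F')\) has a positive lower bound depending only on the pieces.

The polytopes in the proof of Theorem~\ref{thm:main} contain the common
perpendicular \(K\).  They therefore have disjoint facets at distance \(d\),
and \(d\) can be taken below this bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manifolds}]
We have \(\cO/3\cO=\mathbb F_9\).  Put \(N=|\mathrm{GL}_5(\mathbb F_9)|\), and
take \(P\) as in the proof of Theorem~\ref{thm:main} with
\(\sys(P)<\varepsilon/N\).  The kernel of reduction modulo \(3\) has index at
most \(N\) in \(\Gamma(P)\).  It is torsion-free by E3.  It preserves
orientation, because its elements have determinant \(\pm1\) congruent to \(1\)
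modulo \(3\).  It contains a power, of exponent between \(1\) and \(N\), of an
element realizing \(\sys(P)\).  Its quotient is the required manifold.
\end{proof}

\section{External inputs}
\label{sec:external}

\begin{description}[style=nextline]
\item[E1: Reflection groups.]
The facet reflections of a Coxeter polyhedron generate a discrete group with
the corresponding Coxeter presentation.  The polyhedron is a strict
fundamental domain, and the group acts simply transitively on chambers.  Every
wall is a translate of a facet hyperplane.  The stabilizer of a point of the
polyhedron is generated by the reflections in the facets containing it
\cite{Vinberg85}.

\item[E2: Andreev's lemma.]
In a convex polytope with all dihedral angles at most \(\pi/2\), two facets
whose hyperplanes cross share a ridge.  The outward unit normals of any other
pair of facets have product at most \(-1\) \cite{Andreev,Vinberg85}.

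\item[E3: Parabolics and torsion.]
A cocompact discrete subgroup of \(\Isom(\HH^n)\) has no parabolic element and
has positive systole.  A finitely generated torsion subgroup of
\(\mathrm{GL}_m(\R)\) is finite, by Selberg's lemma; see \cite{Ratcliffe}.  By
Minkowski's lemma, a matrix of finite order over \(\cO\) that is congruent to
the identity modulo the odd unramified prime \(3\) is the identity.

\item[E4: Borel density.]
A subspace of \(\mathfrak{so}(4,1)\) that is invariant under the adjoint action
of a lattice is an ideal \cite{Borel}.  Since this Lie algebra is simple, such
a subspace is zero or everything.
\end{description}

\appendix

\section{Dependencies of the main theorem}

\[
\begin{array}{ccc}
\text{finite saturation, no right triangles}
 &\qquad&\text{the Gram matrix \eqref{eq:gram}}\\
\Downarrow&&\Downarrow\\
\text{properties \eqref{eq:reflect} and \eqref{eq:third}}
 &&\cN\to\cN'\to\cM\to\tau\cN\\
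\Downarrow&&\Downarrow\\
\text{local completion (Corollary~\ref{cor:local})}
 &&\text{chains from }\lambda\cN\text{ to }\cN
   \text{ (Proposition~\ref{prop:chain})}
\end{array}
\]
The shell construction combines the two columns.  Lemma~\ref{lem:dense} makes
the set of available facets dense, and Lemma~\ref{lem:short} identifies the
systole.

\end{document}
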